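\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ord}{\textup{ord}}
\newcommand{\Gal}{\textup{Gal}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Undecidability of exponential congruences modulo primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether every prime divides some term of a given integer linear recurrence. The same is true with ``all but finitely many primes'', and already for recurrences of bounded order. Hence Ax's theorem on polynomial congruences has no analogue for exponential congruences, even in one unknown. We use parities of orders to single out roots of unity modulo $p$, and power residues to write a periodic tiling on them. The result for one unknown uses the recent zero-free half-plane for Hecke $L$-functions. For three unknowns classical tools suffice.
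\end{abstract}

\maketitle

\section{Introduction}

Artin's primitive root conjecture and its variants ask for which primes $p$ an exponential congruence is solvable. Hooley \cite{hooley} settled the original conjecture under the generalized Riemann hypothesis (GRH), and the infinitude of the primes with a given admissible primitive root was recently obtained unconditionally in \cite{openai}. The density of the primes for which $a^n \equiv b \pmod{p}$ is solvable is known under GRH \cite{ms}.

Insolvability has been more tractable. Schinzel \cite{schinzel} proved local-global principles for binomial exponential congruences. J\"arviniemi \cite{j1} determined exactly when there are infinitely many primes $p$ for which none of the congruences $a_i^n \equiv b_i \pmod{p}$, $1 \le i \le k$, has a solution. His criterion is the solvability of a finite system of linear incongruences, so it can be checked by an algorithm.

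These are questions about linear recurrences. Call $p$ a \emph{divisor} of a sequence $(u_n)_{n \ge 0}$ if it divides some term. The criterion of \cite{j1} decides whether the recurrence $\prod_i (a_i^n - b_i)$ has infinitely many prime non-divisors. Polynomials are linear recurrences too, and for them there is the following theorem of Ax \cite{ax1, ax2}.

\begin{theorem}[Ax]
There is an algorithm which decides whether a given system of polynomial congruences is solvable modulo every prime. There is also one which decides whether it is solvable modulo all but finitely many primes.
\end{theorem}

One would like a criterion which covers both situations, and in general all congruences $P(n, a_1^n, \ldots, a_k^n) \equiv 0 \pmod{p}$. Here we show that there is none. It is undecidable whether an integer linear recurrence has a prime non-divisor, and whether it has infinitely many.

Davis, Putnam and Robinson \cite{dpr} proved that exponential Diophantine equations are undecidable over the integers. This does not settle the problem modulo primes, as the polynomial case shows. Pasten, Pheidas and Vidaux \cite{ppv} have undecidability results which are uniform in $p$, but these concern infinite rings such as $\F_p[z]$, whereas in our problem each prime is dealt with by a finite computation. The Skolem problem, which asks whether a recurrence has a zero term, has just been announced to be decidable \cite{sk1, sk2}. Granting this, recurrences behave in the opposite way to polynomial equations: the global problem is decidable and the local one is not.

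The source of undecidability is the periodic domino problem of Gurevich and Koryakov \cite{gk}. We will write down a congruence whose insolvability modulo $p$ forces the power residue classes of the numbers $\alpha + 2$, with $\alpha$ ranging over certain roots of unity in $\F_p$, to obey the rules of a tiling. The congruence does not specify the order of these roots of unity. The order is chosen by the prime, so one congruence searches through tilings of every size. Conversely, Kummer theory and the Chebotarev density theorem, applied much as in \cite{j1}, produce primes which display a prescribed tiling.

We construct the congruences in Section \ref{sec:elementary} and state the results in Section \ref{sec:results}. Notation and background are collected in Sections \ref{sec:notation} and \ref{sec:kummer}, and the remaining sections contain the proofs.

\section{Exponential congruences and colorings}
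\label{sec:elementary}

We begin with the combinatorial problem which the congruences will express.

\begin{definition}
A \emph{rule set} consists of a finite set $\Sigma$ and a subset $\mathcal{A} \subset \Sigma^5$. Let $e \in \Z_+$. A coloring $g : \Z^2 \to \Sigma$ is called
\begin{itemize}
\item \emph{$e$-valid}, if for all $i, j \in \Z$ one has
$$\big(g(i, j),\ g(i, j+1),\ g(i+1, j),\ g(i+1, j+1),\ g(i + 2^e, j)\big) \in \mathcal{A},$$
\item \emph{periodic}, if it is invariant under a subgroup of finite index in $\Z^2$.
\end{itemize}
\end{definition}

The following form of the periodic domino problem is proved in Section \ref{sec:tiling}.

\begin{proposition}
\label{prop:tiling}
Let $W \subset \Z_+$ be recursively enumerable. There is a rule set with the following properties for all $e \in \Z_+$.
\begin{itemize}
\item[(i)] If there is a periodic $e$-valid coloring, then $e \in W$.
\item[(ii)] If $e \in W$, then there are a power of two $N > 2^e$ and a map $h : \Z/N^2\Z \to \Sigma$ such that the coloring $(i, j) \mapsto h(i - Nj)$ is $e$-valid.
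\end{itemize}
\end{proposition}

Fix $W$ and such a rule set. Let $t = 2 \cdot 10^6$, and let $a_1 = 7, a_2 = 11, \ldots, a_t$ be the first $t$ primes greater than $5$. Fix a prime $\ell > \max(a_t, |\Sigma|)$ and identify $\Sigma$ with a subset of $\{0, 1, \ldots, \ell - 1\}$.

We say that a prime $p$ is \emph{suitable} if $z^{\ell} \equiv 7 \pmod{p}$ is insolvable. In this case $p \equiv 1 \pmod{\ell}$, and $7$ generates $\F_p^*$ modulo $\ell$th powers.

Modulo a suitable prime, several congruences can be combined into one by the usual device of a norm form. Define
$$Q(X_1) = X_1, \qquad Q(X_1, \ldots, X_{k+1}) = Q(X_1, \ldots, X_k)^{\ell} - 7X_{k+1}^{\ell}.$$

\begin{lemma}
\label{lem:norm}
Let $p$ be suitable and let $x_1, \ldots, x_k \in \F_p$. Then $Q(x_1, \ldots, x_k) = 0$ if and only if $x_1 = \cdots = x_k = 0$.
\end{lemma}

\begin{proof}
The only solution of $x^{\ell} = 7y^{\ell}$ in $\F_p$ is $x = y = 0$. Now use induction on $k$.
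\end{proof}

We also need to test five power residue conditions with a single unknown. Let
$$R(Z, S_1, \ldots, S_5) = \prod_{\gamma_1^{\ell} = S_1} \cdots \prod_{\gamma_5^{\ell} = S_5} (Z - \gamma_1 - \cdots - \gamma_5).$$
By the theorem on symmetric polynomials, $R$ is a polynomial with integer coefficients. If $s_1, \ldots, s_5 \in \F_p$ are $\ell$th powers, possibly zero, then $R(Z, s_1, \ldots, s_5)$ has a root in $\F_p$. Put
$$\Psi_e(Z, X, Y) = \prod_{c \in \{0, \ldots, \ell - 1\}^5 \setminus \mathcal{A}} R\big(Z, 7^{c_1}(X_1 + 2), \ldots, 7^{c_5}(X_5 + 2)\big),$$
where
$$(X_1, \ldots, X_5) = \big(X,\ Y,\ X^5,\ Y^5,\ X^{5^{2^e}}\big).$$

\begin{lemma}
\label{lem:color}
Let $p$ be suitable, and let $\alpha, \beta \in \F_p^*$ have the same order, this order being a power of two. Assume that $\Psi_e(z, \alpha^k, \beta^k) \neq 0$ for all $z \in \F_p$ and all odd $k \ge 1$. Then $e \in W$.
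\end{lemma}

\begin{proof}
Define the color of $x \in \F_p$ to be the least $c \ge 0$ for which $7^c(x + 2)$ is an $\ell$th power. It exists and is less than $\ell$. Write $\beta = \alpha^{\mu}$ with $\mu$ odd. Let $g(i, j)$ be the color of $\alpha^k$, where $k = 5^i\mu^j$ is read modulo a large power of two. Then $g$ is periodic.

For this $k$ and $(X, Y) = (\alpha^k, \beta^k)$, the colors of $X_1, \ldots, X_5$ are
$$g(i, j),\ g(i, j+1),\ g(i+1, j),\ g(i+1, j+1),\ g(i + 2^e, j).$$
If this tuple were not in $\mathcal{A}$, the corresponding factor of $\Psi_e(Z, \alpha^k, \beta^k)$ would have a root in $\F_p$. Hence $g$ takes values in $\Sigma$ and is $e$-valid, and Proposition \ref{prop:tiling}(i) applies.
\end{proof}

Our congruence is built from the expression
\begin{equation}
\label{eq:F}
\begin{split}
F_e(z, n) = {} & a_1 \cdots a_t \, (z^2 - 3)(z^2 - 5)(z^{\ell} - 7)(7^{2n+1} - 1) \\
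& \times Q\Big(a_1^{2n} - 1, \ldots, a_t^{2n} - 1,\ \prod_{i = 1}^t (a_i^n + 1),\ \Psi_e(z, 3^n, 5^n)\Big).
\end{split}
\end{equation}
The first line makes the congruence solvable for those primes to which we could not apply Lemma \ref{lem:color}. On the second line, the first $t + 1$ arguments of $Q$ restrict the exponents $n$ at which $\Psi_e$ is tested. We take many bases $a_i$ so that, for a typical prime, only a few roots of unity $3^n$ and $5^n$ survive this restriction.

\section{Results}
\label{sec:results}

The main result says that the existence of a prime non-divisor can express any recursively enumerable condition.

\begin{theorem}
\label{thm:main}
Let $W \subset \Z_+$ be recursively enumerable, let $e \in \Z_+$, and let $u_n = F_e(n, n)$ with $F_e$ as in \eqref{eq:F}. There is a prime dividing no term of $(u_n)_{n \ge 0}$ if and only if $e \in W$.

Moreover, if $e \in W$, then the primes dividing no term have positive lower density.
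\end{theorem}

The parameter $e$ enters only through $X_5$. Thus
$$u_n = P(n, 3^n, 5^n, a_1^n, \ldots, a_t^n, b_e^n), \qquad b_e = 3^{5^{2^e}},$$
where $P$ is an integer polynomial which does not depend on $e$. In particular $(u_n)$ is an integer linear recurrence whose order is bounded independently of $e$. Its characteristic roots are positive integers, so it is non-degenerate. Its coefficients and initial values can be computed from $e$.

\begin{corollary}
\label{cor:undec}
There is an integer $d$ such that each of the following properties is undecidable for non-degenerate integer linear recurrences of order at most $d$.
\begin{itemize}
\item[(i)] Every prime divides some term.
\item[(ii)] All but finitely many primes divide some term.
\item[(iii)] The primes dividing some term have density one.
\end{itemize}
Property (i) is $\Pi^0_1$-complete.
\end{corollary}

\begin{proof}
Let $W$ be the halting set. For the recurrence of Theorem \ref{thm:main}, each of the properties is equivalent to $e \notin W$. A recurrence is eventually periodic modulo $p$, so one can decide whether a given $p$ is a divisor. Hence (i) is in $\Pi^0_1$.
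\end{proof}

Since every prime divides a term of $v_n = n$, it is also undecidable whether two recurrences have the same prime divisors. Here are two further consequences.

\begin{corollary}
\label{cor:bound}
\leavevmode
\begin{itemize}
\item[(i)] The least prime non-divisor of an integer linear recurrence, when there is one, is not bounded by any computable function of the coefficients and initial values.
\item[(ii)] For every consistent, recursively axiomatized extension of Peano arithmetic there is an integer linear recurrence such that every prime divides some term, but the theory does not prove this.
\end{itemize}
\end{corollary}

\begin{proof}
A bound as in (i) would decide property (i) of Corollary \ref{cor:undec}. A theory as in (ii) proves no false $\Pi^0_1$ sentence, and its theorems are recursively enumerable. A $\Pi^0_1$-complete set is not recursively enumerable.
\end{proof}

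For the same reason, solvability modulo every prime is not equivalent to the existence of any kind of checkable global witness, such as an integer zero or a twisted rational zero (see \cite{bacik}).

The proof of Theorem \ref{thm:main} has one input which is not classical. This is the zero-free half-plane of the preprint \cite{openai}, quoted as Theorem \ref{thm:zero} below and used as a black box. It is a weak consequence of GRH. With two more unknowns it is not needed at all.

\begin{theorem}
\label{thm:three}
No algorithm decides, for a given polynomial $P$ with integer coefficients, whether the congruence
$$P(n, 3^n, 5^n, 7^n, 7^{n_1}, 7^{n_2}) \equiv 0 \pmod{p}$$
has a solution $n, n_1, n_2 \ge 0$ for every prime $p$. The same holds if one asks for all but finitely many primes, or for a set of primes of density one.
\end{theorem}

So far an unknown has appeared both as an exponent and as a polynomial variable. This can be avoided if sets of primes of density zero are ignored. Recall that a recurrence is \emph{simple} if its characteristic roots are distinct.

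\begin{theorem}
\label{thm:simple}
\leavevmode
\begin{itemize}
\item[(i)] There is an integer $k$ such that no algorithm decides whether a given congruence
$$P(3^{n_1}, 5^{n_1}, 7^{n_1}, \ldots, 3^{n_k}, 5^{n_k}, 7^{n_k}) \equiv 0 \pmod{p},$$
with $P$ an integer polynomial, is solvable for a set of primes of density one.
\item[(ii)] There is a reduced residue class such that no algorithm decides whether the prime non-divisors of a given simple integer linear recurrence have density zero in this class.
\end{itemize}
\end{theorem}

Part (ii) depends on Theorem \ref{thm:zero}, and part (i) does not. We do not know whether the residue class in (ii) can be removed. We also stress that all our moduli are primes. The results have no bearing on the truth of Skolem's conjecture, which concerns solvability modulo all integers.

\section{Notation and conventions}
\label{sec:notation}

Throughout, $p$ and $q$ are primes, and densities are taken relative to the set of all primes. We write $\ord_p(a)$ for the multiplicative order of $a$ modulo $p$, $v_q$ for the $q$-adic valuation, and $\zeta_k$ for a primitive $k$th root of unity. For $p \nmid a_1 \cdots a_t$ we let $\Gamma_p$ be the subgroup of $\F_p^*$ generated by $a_1, \ldots, a_t$.

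By the Chinese remainder theorem, the residues of $n$ modulo $p$ and modulo $p - 1$ may be chosen independently. Hence, if $p$ divides none of the bases, then $F_e(n, n) \equiv 0 \pmod{p}$ is solvable exactly when $F_e(z, n) \equiv 0 \pmod{p}$ is.

The Chebotarev density theorem will be applied in the following form.

\begin{theorem}[Chebotarev]
\label{thm:cheb}
Let $L/\Q$ be a finite Galois extension and let $\sigma \in \Gal(L/\Q)$. Consider the primes $p$ for which there is a prime $\mathfrak{P}$ of $L$ above $p$ with
$$\sigma(x) \equiv x^p \pmod{\mathfrak{P}} \quad \text{for all } x \in \mathcal{O}_L.$$
These primes have a density, and it is at least $1/[L : \Q]$.
\end{theorem}

\section{Background on Kummer extensions}
\label{sec:kummer}

The first two lemmas show that the power residue conditions we need do not interfere with each other.

\begin{lemma}
\label{lem:kummer2}
Let $M$ be even, let $K$ be a cyclotomic field containing $\zeta_M$, and let $b_1, \ldots, b_k$ be distinct primes. For any $(M/2)$th roots of unity $\xi_1, \ldots, \xi_k$ there is an automorphism of $K(b_1^{1/M}, \ldots, b_k^{1/M})$ over $K$ which multiplies $b_i^{1/M}$ by $\xi_i$ for all $i$.
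\end{lemma}

\begin{proof}
By Kummer theory it suffices to show that if $\prod b_i^{x_i}$ is an $M$th power in $K$, then $M/2$ divides every $x_i$. The positive real $M$th root $\gamma$ of such a product lies in $K$. So $\Q(\gamma)$ is real and Galois over $\Q$, and the only possible conjugates of $\gamma$ are $\pm\gamma$. Thus $\gamma^2 \in \Q$, which gives the claim.
\end{proof}

\begin{lemma}
\label{lem:kummerl}
Let $M \ge 4$ be a power of two, let $\zeta = \zeta_M$, and let $K$ be a cyclotomic field containing $\zeta$. The numbers $7$ and $\zeta^k + 2$, $k \in (\Z/M\Z)^*$, are independent in $K^*/K^{*\ell}$.
\end{lemma}

\begin{proof}
First let $K = \Q(\zeta)$. We have
$$\prod_{k \in (\Z/M\Z)^*} (\zeta^k + 2) = 2^{M/2} + 1.$$
This is not of the form $x^{\ell}$ with $x \in \Z$, because $x^{\ell} - 1$ would have the odd divisor $(x^{\ell} - 1)/(x - 1) > 1$. Choose a prime $q$ with $\ell \nmid v_q(2^{M/2} + 1)$. Then $q$ is odd, and $q \neq 7$ since $-1$ is not a power of $2$ modulo $7$.

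The factors $\zeta^k + 2$ are conjugate, so each of them is divisible by a prime $\mathfrak{q}_k$ above $q$. Their differences divide a power of two, so $\mathfrak{q}_k$ divides no other factor. As $q$ is unramified, the valuation of $\zeta^k + 2$ at $\mathfrak{q}_k$ is $v_q(2^{M/2} + 1)$. Consequently, if $7^x \prod_k (\zeta^k + 2)^{x_k}$ is an $\ell$th power, then $\ell \mid x_k$ for all $k$. Since $7$ is unramified, also $\ell \mid x$.

For general $K$, suppose that $\gamma \in \Q(\zeta)$ is an $\ell$th power in $K$ but not in $\Q(\zeta)$. A root in $K$ of the irreducible polynomial $X^{\ell} - \gamma$ then generates a Galois extension of $\Q(\zeta)$ of degree $\ell$. This extension contains $\zeta_{\ell}$, which has degree $\ell - 1$ over $\Q(\zeta)$, a contradiction.
\end{proof}

To control the index of $\Gamma_p$ we have to deal with infinitely many Kummer extensions at once. We use \cite[Theorem 1.2]{openai}.

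\begin{theorem}
\label{thm:zero}
Let $K$ be a cyclotomic field containing $\zeta_{12}$. The $L$-function of a finite order Hecke character of $K$ has no zeros in the half-plane $\operatorname{Re} s > 1 - 10^{-6}$.
\end{theorem}

Our value of $t$ comes from this width. With the half-plane $\operatorname{Re} s > 7/8$ of \cite{liu} one could take $t = 9$. Theorem \ref{thm:zero} enters only through the next lemma, whose proof follows Hooley \cite{hooley} and Gupta and Murty \cite{gm}.

\begin{lemma}
\label{lem:index}
Let $y \ge 7$. The primes $p$ for which the index $[\F_p^* : \Gamma_p]$ has a prime factor $q > y$ have upper density $O(1/y)$.
\end{lemma}

\begin{proof}
We count such primes $p \le x$.

If $q > x^{1/t}$, then $|\Gamma_p| < U := x^{1 - 1/t}$. Two of the products $\prod a_i^{k_i}$ with $0 \le k_i \le U^{1/t}$ are then congruent modulo $p$. So $p$ divides the numerator of some non-zero number $\prod a_i^{k_i} - 1$ with $|k_i| \le U^{1/t}$. There are $O(U)$ such numerators, each with $O(U^{1/t})$ prime factors. This case therefore gives $O(x^{1 - 1/t^2})$ primes.

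If $y < q \le x^{1/t}$, then $p$ splits completely in $E = \Q(\zeta_q, 7^{1/q})$. This field has degree $q(q-1)$, and the logarithm of its absolute discriminant is $O(q^2 \log q)$. The field $E(\zeta_{12})$ is abelian over $\Q(\zeta_{12q})$, so by Theorem \ref{thm:zero} its zeta function has no zeros in $\operatorname{Re} s > 1 - 2/t$. It is also abelian over $E$, so its zeta function is that of $E$ times an entire function. Hence the zeta function of $E$ has no zeros there either.

Fix a smooth function $\varphi \ge 0$ which is supported on $[1/2, 3]$ and equals $1$ on $[1, 2]$, and let $\widetilde{\varphi}$ be its Mellin transform. For $X \ge 2$ the explicit formula for $E$ gives
$$\sum_{\mathfrak{n}} \Lambda(\mathfrak{n}) \varphi\Big(\frac{N\mathfrak{n}}{X}\Big) = \widetilde{\varphi}(1)X - \sum_{\rho} \widetilde{\varphi}(\rho)X^{\rho} + O(q^2 \log q),$$
where $\rho$ runs over the non-trivial zeros. There are $O(q^2 \log(q(|T| + 2)))$ zeros with $|\operatorname{Im} \rho - T| \le 1$ by \cite[Lemma 5.4]{lo}, so the right hand side is $O(X + X^{1 - 2/t}q^2 \log q)$. Each completely split $p \in [X, 2X]$ contributes $q(q-1)\log p$ to the left hand side. Summing dyadically, the number of completely split $p \le x$ is
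$$\ll \frac{x}{q^2 \log x} + x^{1 - 2/t} \log q.$$
The sum of this over $y < q \le x^{1/t}$ is $O(x/(y \log x) + x^{1 - 1/t})$.
\end{proof}

\section{Proof of Proposition \ref{prop:tiling}}
\label{sec:tiling}

We use a known method: an aperiodic tile set forces every periodic pattern to contain walls, and a Turing machine is run between the walls (compare \cite{jeandel, jv}). What has to be added is that $e$ is read through a single long-range comparison, and that the pattern can be wrapped around a cyclic group whose order is a power of two.

\subsection*{Spaced tilings}
Wang tiles are unit squares with colored edges, and adjacent tiles must agree on their common edge. By Berger's theorem \cite{berger} there is a finite set $T_0$ of Wang tiles which tiles the plane, but not periodically. For each color $c$ of $T_0$ add a \emph{spacer}, a tile with $c$ on its top and bottom edges and a new color $*$ on its left and right edges. A \emph{spaced tiling} is a tiling by the enlarged set in which no spacer lies directly above another. We note two facts.
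\begin{itemize}
\item[(a)] The plane has no periodic spaced tiling. Indeed, a row containing a spacer consists of spacers, and deleting these rows would leave a periodic tiling by $T_0$.
\item[(b)] Every vertical strip of finite width has a spaced tiling whose vertical period is a power of two. To see this, restrict a $T_0$-tiling of the plane to the strip. Two of its rows are equal, which yields a tiling of the strip with some period $m$. By inserting rows of spacers we can obtain any period in $[m, 2m]$.
\end{itemize}

\subsection*{Local rules}
Choose a deterministic Turing machine with tape cells $0, 1, 2, \ldots$ and the following property. When started at cell $0$ on the tape with $1$ at the multiples of $w$ and $0$ elsewhere, it never moves to the left of cell $0$, and it halts if and only if $w = 2^e$ for some $e \in W$. Such a machine measures the distance between the first two ones, treats the rest of the initial tape as blank, and enumerates $W$.

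We label each cell $(i, j) \in \Z^2$ with six bits $V, H, \Delta, B, V', H'$, two tiles, a tape symbol, and possibly a head in some state. A labeling is \emph{legal} if it obeys the following rules.
\begin{itemize}
\item[(R1)] The bits $V, V', B$ depend only on $i$, the bits $H, H'$ only on $j$, and $\Delta$ only on $i - j$.
\item[(R2)] In no cell are exactly two of $V, H, \Delta$ equal to $1$. Also $V' \le V$ and $H' \le H$.
\item[(R3)] $B(i + 1) \equiv B(i) + V(i) \pmod{2}$.
\item[(R4)] Draw a \emph{wall} along the left side of each column with $V' = 1$ and along the bottom of each row with $H' = 1$. The first tiles form a spaced tiling, except that they need not match across vertical walls. The second tiles obey the reflection of this rule in the line $i = j$, so they need not match across horizontal walls.
\item[(R5)] If $H'(j) = 1$, then cell $(i, j)$ has the tape symbol $V(i)$. It has a head in the initial state if $V'(i) = 1$, and no head otherwise. Moreover every head in row $j - 1$ has halted.
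\item[(R6)] If $H'(j) = 0$, then row $j$ is obtained from row $j - 1$ by letting every head make one step, halted heads staying in place. No head crosses a wall and no two heads meet.
\end{itemize}
Each rule can be checked by inspecting the $3 \times 3$ squares of the labeling. Put $w = 2^e$ and consider the additional condition
\begin{equation}
\label{eq:flip}
B(i + w) \neq B(i) \quad \text{for all } i.
\end{equation}

We claim that if a periodic legal labeling satisfies \eqref{eq:flip}, then $e \in W$. By (a) and (R4) there are both vertical and horizontal walls, and by periodicity they cut the plane into finite rectangles. In particular the sets $I = \{i : V(i) = 1\}$ and $J = \{j : H(j) = 1\}$ are non-empty.

Let $i, i' \in I$ and $j \in J$. By (R2) we have $\Delta = 1$ on the diagonal through $(i, j)$. This diagonal contains $(i', j + i' - i)$, so $j + i' - i \in J$. In the same way $I + J - J \subset I$, and therefore $I + I - I \subset I$. Being periodic, $I$ is thus a residue class modulo some $m \ge 1$. By (R3) and \eqref{eq:flip}, any $w$ consecutive integers contain an odd number of elements of $I$. If $m \nmid w$, both of the counts $\lfloor w/m \rfloor$ and $\lfloor w/m \rfloor + 1$ would occur. So $w/m$ is an odd integer, that is, $m = w$. By (R5) and (R6), each rectangle now contains a halting run of the machine on the tape belonging to $w$. Hence $e \in W$.

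Conversely, let $e \in W$. Let $V$, $H$ and $\Delta$ indicate that $w \mid i$, $w \mid j$ and $w \mid i - j$, respectively, and define $B$ by (R3). Then \eqref{eq:flip} holds. Place the walls at the multiples of a power of two which exceeds both $w$ and the running time of the machine. Write the run in every rectangle, and fill in the tiles using (b). We obtain a legal labeling with periods $(N, 0)$ and $(0, N)$, where $N > w$ is a power of two.

\subsection*{The rule set}
Let $T$ be the set of labeled $3 \times 3$ squares which violate no rule. A legal labeling is the same thing as a map $\tau : \Z^2 \to T$ whose horizontally and vertically adjacent values overlap correctly. By the bit $B$ of a square we mean the one in its lower left corner.

Let $\Sigma = T \times \{0, 1\}$ and write a coloring as $g = (\tau', \epsilon)$. Define $\mathcal{A}$ so that $e$-validity amounts to the following four conditions for all $i, j$.
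\begin{itemize}
\item $\epsilon(i, j + 1) = \epsilon(i, j)$, so that we may write $\epsilon(i)$.
\item $\tau'(i, j + 1)$ fits above $\tau'(i, j)$.
\item $\tau'(i + 1, j + \epsilon(i))$ fits to the right of $\tau'(i, j)$.
\item The squares $\tau'(i, j)$ and $\tau'(i + 2^e, j)$ have different bits $B$.
\end{itemize}
The set $\mathcal{A}$ does not depend on $e$.

Suppose that $g$ is $e$-valid and has periods $(m, 0)$ and $(0, m)$. Define $s : \Z \to \Z$ by $s(0) = 0$ and $s(i + 1) = s(i) + \epsilon(i)$. Then $\tau(i, j) = \tau'(i, j + s(i))$ is a legal labeling with periods $(m^2, 0)$ and $(0, m)$. It satisfies \eqref{eq:flip}, since $B$ is constant on columns. This proves (i).

If $e \in W$, take the labeling $\tau$ with period $N$ constructed above. Let $\epsilon(i) = 1$ exactly when $N \mid i + 1$, and let $\tau'(i, j) = \tau(i, j - \lfloor i/N \rfloor)$. This coloring is $e$-valid, and it is invariant under $(N, 1)$ and $(0, N)$. These two vectors generate the kernel of the map $(i, j) \mapsto i - Nj \bmod N^2$, which proves (ii). \qed

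\section{Necessity of the condition of Theorem \ref{thm:main}}
\label{sec:necessity}

Let $p$ be a prime dividing no term $F_e(n, n)$. We show that $e \in W$.

The first line of \eqref{eq:F} tells us that $p \nmid 30a_1 \cdots a_t$, that $3$ and $5$ are quadratic non-residues, that $p$ is suitable, and that $\ord_p(7)$ is even. In particular $F_e(z, n) \not\equiv 0 \pmod{p}$ for all $z$ and $n$.

Write $p - 1 = 2^jr$ with $r$ odd, and let $s = v_2(|\Gamma_p|)$. Then $1 \le s \le j$. Put $n_0 = 2^{s-1}r$ and let $k \ge 1$ be odd. The order of the cyclic group $\Gamma_p$ divides $2kn_0$ but not $kn_0$. So $a_i^{2kn_0} \equiv 1$ for every $i$, and $a_i^{kn_0} \equiv -1$ for some $i$. The first $t + 1$ arguments of $Q$ in \eqref{eq:F} therefore vanish modulo $p$ at $n = kn_0$, and the last one cannot. Thus
$$\Psi_e(z, 3^{kn_0}, 5^{kn_0}) \not\equiv 0 \pmod{p}$$
for all $z$ and all odd $k \ge 1$. As $3$ and $5$ are non-residues, both $3^{n_0}$ and $5^{n_0}$ have order $2^{j - s + 1}$. Lemma \ref{lem:color} gives $e \in W$.

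\section{Sufficiency of the condition of Theorem \ref{thm:main}}
\label{sec:sufficiency}

Let $e \in W$. The argument has two steps. We first transfer the coloring of Proposition \ref{prop:tiling}(ii) to the primitive $M$th roots of unity, for a suitable power of two $M$, and find primes whose power residues reproduce it. We then keep those primes for which the index of $\Gamma_p$ has no odd prime factor. For them, no other roots of unity are tested in \eqref{eq:F}.

Take $N$ and $h$ from Proposition \ref{prop:tiling}(ii) and put $M = 4N^2$. Let $D_0 = 15\ell M^2 a_1 \cdots a_t$, and define a reduced class $d_0$ modulo $D_0$ by
$$d_0 \equiv 1 \pmod{\ell M^2}, \qquad d_0 \equiv 2 \pmod{15}, \qquad d_0 \equiv 4 \pmod{a_1 \cdots a_t}.$$
By quadratic reciprocity, $3$ and $5$ are non-residues modulo any prime $p \equiv d_0 \pmod{D_0}$. We call such a prime \emph{special} if the following conditions hold with $m = (p-1)/M$.
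\begin{itemize}
\item[(S1)] $p$ is suitable.
\item[(S2)] $a_i^m \equiv -1 \pmod{p}$ for all $i$.
\item[(S3)] $\Psi_e(z, 3^{km}, 5^{km}) \not\equiv 0 \pmod{p}$ for all $z \in \Z$ and all odd $k \ge 1$.
\end{itemize}

\begin{proposition}
\label{prop:special}
Let $D$ be a multiple of $D_0$, and let $d \equiv d_0 \pmod{D_0}$ be coprime to $D$. The special primes $p \equiv d \pmod{D}$ have lower density at least $\kappa/\phi(D)$, where $\kappa = M^{-t-2}\ell^{-M}$.
\end{proposition}

\begin{proof}
Every $k \in (\Z/M\Z)^*$ is uniquely of the form $\pm 5^i$ with $i \in \Z/N^2\Z$. Define $f(\pm 5^i) = h(i)$ and $\mu = 5^{-N} \in (\Z/M\Z)^*$. Given $k$, put
$$(k_1, \ldots, k_5) = (k,\ \mu k,\ 5k,\ 5\mu k,\ 5^{2^e}k).$$
The $e$-validity of $(i, j) \mapsto h(i - Nj)$ says that
\begin{equation}
\label{eq:allowed}
(f(k_1), \ldots, f(k_5)) \in \mathcal{A}.
\end{equation}
Since $2 \le 2^e < N$, the numbers $0, -N, 1, 1 - N, 2^e$ are distinct modulo $N^2$. Hence $k_1, \ldots, k_5$ are distinct.

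Let $K = \Q(\zeta_D)$, $\zeta = \zeta_M$ and $\omega = \zeta_{\ell}$. Let $L$ be generated over $K$ by the $M$th roots of $3, 5, a_1, \ldots, a_t$ and the $\ell$th roots of $7$ and of $\zeta^k + 2$, $k \in (\Z/M\Z)^*$. Then $L/\Q$ is Galois of degree at most $\phi(D)/\kappa$. We claim that the automorphism $\zeta_D \mapsto \zeta_D^d$ of $K$ has an extension $\sigma$ to $L$ sending
$$3^{1/M} \mapsto \zeta \, 3^{1/M}, \qquad 5^{1/M} \mapsto \zeta^{\mu} \, 5^{1/M}, \qquad a_i^{1/M} \mapsto -a_i^{1/M},$$
$$7^{1/\ell} \mapsto \omega \, 7^{1/\ell}, \qquad (\zeta^k + 2)^{1/\ell} \mapsto \omega^{-f(k)}(\zeta^k + 2)^{1/\ell}.$$

Indeed, any extension fixes $\zeta$ and $\omega$, and so multiplies each of these radicals by a root of unity. The field $K$ contains $\sqrt{3}$, $\sqrt{5}$ and all $\sqrt{a_i}$. By the choice of $d_0$, the first two change sign and the others are fixed. So the multipliers of the $M$th roots agree with the desired ones up to $(M/2)$th roots of unity, and Lemma \ref{lem:kummer2} allows us to correct them. By Lemma \ref{lem:kummerl} and Kummer theory, the multipliers of the $\ell$th roots can be changed arbitrarily. The two corrections are independent, as the corresponding extensions of $K$ have coprime degrees. This proves the claim.

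Let $p \nmid D$ and $\mathfrak{P}$ be as in Theorem \ref{thm:cheb} for this $\sigma$. Then $p \equiv d \pmod{D}$, and modulo $\mathfrak{P}$ we have
$$7^{(p-1)/\ell} \equiv \omega, \qquad a_i^m \equiv -1, \qquad 3^m \equiv \zeta, \qquad 5^m \equiv \zeta^{\mu}.$$
The first two congruences give (S1) and (S2). It remains to check (S3) for all but finitely many of these primes.

The monic polynomial $\Psi_e(Z, \zeta^k, \zeta^{\mu k})$ splits over $\mathcal{O}_L$. Each of its roots has the form
$$\theta = \gamma_1 + \cdots + \gamma_5, \qquad \gamma_j^{\ell} = 7^{c_j}(\zeta^{k_j} + 2),$$
with $c \in \{0, \ldots, \ell - 1\}^5 \setminus \mathcal{A}$, and
$$\sigma(\theta) - \theta = \sum_{j = 1}^5 \big(\omega^{c_j - f(k_j)} - 1\big)\gamma_j.$$
By \eqref{eq:allowed}, at least one coefficient in this sum is non-zero. The $k_j$ are distinct, so by Lemma \ref{lem:kummerl} the group $\Gal(L/K)$ acts on $\gamma_1, \ldots, \gamma_5$ through distinct characters. These numbers are thus linearly independent over $K$, and $\sigma(\theta) \neq \theta$.

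If (S3) fails, then one of these roots $\theta$ is congruent to a rational integer modulo $\mathfrak{P}$. Then $\sigma(\theta) \equiv \theta^p \equiv \theta$, so $\mathfrak{P}$ divides one of finitely many non-zero numbers. This excludes only finitely many $p$.
\end{proof}

We now carry out the second step. Let $y \ge 7$, and let $D$ be the least common multiple of $D_0$ and the primes $q \le y$. Sum the bound of Proposition \ref{prop:special} over the classes $d$ satisfying $d \not\equiv 1 \pmod{q}$ for every $q \le y$ with $q \nmid D_0$. We get a set of special primes of lower density at least
\begin{equation}
\label{eq:mertens}
\frac{\kappa}{\phi(D_0)} \prod_{q \le y,\ q \nmid D_0} \frac{q - 2}{q - 1} \gg \frac{1}{\log y},
\end{equation}
where the implied constant does not depend on $y$. For these primes, no odd prime $q \le y$ other than $\ell$ divides $p - 1$. By (S1), $\ell$ does not divide the index of $\Gamma_p$. Take $y$ so large that \eqref{eq:mertens} exceeds the bound $O(1/y)$ of Lemma \ref{lem:index}. It follows that the special primes for which $[\F_p^* : \Gamma_p]$ is a power of two have positive lower density.

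Let $p$ be such a prime. We show that $F_e(z, n) \not\equiv 0 \pmod{p}$ for all $z$ and $n$. The first line of \eqref{eq:F} does not vanish, because $p \nmid D_0$, the numbers $3$ and $5$ are non-residues, $p$ is suitable, and $\ord_p(7)$ is even by (S2).

Suppose that the second line vanishes. By Lemma \ref{lem:norm}, all arguments of $Q$ vanish. From $a_i^{2n} \equiv 1$ for all $i$ we see that $|\Gamma_p|$ divides $2n$, so the odd part of $p - 1$ divides $n$. For some $i$ we have $a_i^n \equiv -1 \equiv a_i^m$, so $v_2(n) = v_2(m)$. Hence $n$ is an odd multiple of $m$. But then the last argument does not vanish, by (S3). This contradiction completes the proof of Theorem \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:three}}
\label{sec:three}

Lemma \ref{lem:index} was needed to keep odd primes out of the orders of the tested elements $3^n$ and $5^n$. With two more unknowns we can instead require these elements to be powers of $7$. An odd prime $q$ can then divide their orders only if $q^2 \mid p - 1$, and such primes are easy to avoid. Define
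\begin{align*}
G_e(z, n, n_1, n_2) = {} & (z^2 - 3)(z^2 - 5)(z^{\ell} - 7) \, Q\big(7^n - 1,\ 3^n - 7^{2n_1 + 1}\big) \\
& \times Q\big(7^n + 1,\ 3^n - 7^{n_1},\ 5^n - 7^{n_2},\ \Psi_e(z, 3^n, 5^n)\big).
\end{align*}
We prove two statements. If $e \notin W$, then $G_e \equiv 0 \pmod{p}$ is solvable for every $p$. If $e \in W$, then it is insolvable for a set of primes of positive lower density.

The theorem follows by taking $W$ non-recursive and substituting $z = n$. This substitution does not affect solvability: for $p \le 7$ one of the first three factors has a root, and for $p > 7$ we use the Chinese remainder theorem.

Below we write $p - 1 = 2^jr$ with $r$ odd, and $s = v_2(\ord_p(7))$.

Assume first that the congruence is insolvable modulo $p$. Then $p$ is suitable, and $3$ and $5$ are non-residues. The element $3^{2^sr}$ has order $2^{j-s}$, and $7^r$ has order $2^s$. If $j \ge 2s$, we could therefore solve $3^n \equiv 7^r$ with $2^sr \mid n$, and the fourth factor would vanish. So $j < 2s$. Put $n_0 = 2^{s-1}r$. Then $7^{kn_0} \equiv -1$ for odd $k$. The elements $3^{n_0}$ and $5^{n_0}$ have order $2^{j-s+1} \le 2^s$, so they are powers of $7$. Since the last factor does not vanish, $\Psi_e(z, 3^{kn_0}, 5^{kn_0}) \not\equiv 0$ for all $z$ and all odd $k \ge 1$. By Lemma \ref{lem:color}, $e \in W$.

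Assume then that $e \in W$. Apply Proposition \ref{prop:special} with $D$ the least common multiple of $D_0$ and the squares of the odd primes $q \le y$. The special primes with $q^2 \nmid p - 1$ for all these $q$ have lower density at least
$$\frac{\kappa}{\phi(D_0)} \Big(1 - \frac{1}{\ell}\Big) \prod_{q \ge 3} \Big(1 - \frac{1}{q(q-1)}\Big),$$
which is positive and independent of $y$. On the other hand, the primes $p \le x$ with $q^2 \mid p - 1$ for some $q > y$ number $O(x/(y \log x) + x^{3/4})$. Here we use the Brun--Titchmarsh inequality for $q \le x^{1/4}$ and the trivial bound $x/q^2$ for larger $q$. Hence the special primes for which $r$ is squarefree have positive lower density.

Let $p$ be such a prime and let $m = (p-1)/M$. The first three factors of $G_e$ do not vanish. By (S2) we have $s = v_2(m) + 1$, and as $M^2 \mid p - 1$ this gives $j < 2s$. If $7^n \equiv 1$, then
$$v_2(\ord_p(3^n)) \le j - s < s = v_2(\ord_p(7^{2n_1 + 1})),$$
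so by Lemma \ref{lem:norm} the fourth factor does not vanish.

Suppose that the last factor vanishes, and hence that all its arguments do. Then $7^n \equiv -1$, so $v_2(n) = v_2(m)$. Let $q \mid r$. If $q \mid \ord_p(7)$, then $q \mid n$, and since $q^2 \nmid p - 1$, the orders of $3^n$ and $5^n$ are prime to $q$. If $q \nmid \ord_p(7)$, the same holds because $3^n$ and $5^n$ are powers of $7$. So both orders are powers of two. Choose an odd $k \ge 1$ with $km \equiv n \pmod{2^j}$. The orders of $3^{n - km}$ and $5^{n - km}$ are odd and are powers of two, so $3^n \equiv 3^{km}$ and $5^n \equiv 5^{km}$. This contradicts (S3). \qed

\section{Proof of Theorem \ref{thm:simple}}

In Sections \ref{sec:sufficiency} and \ref{sec:three} we proved insolvability for all values of $z$. So we may replace $z$ by any expression which takes every value modulo almost all primes, independently of the exponents already in use.

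We need the following case of a theorem of Bourgain \cite[Theorem A]{bourgain}. There is a $\delta > 0$ such that for all large $p$ and all $A_1, \ldots, A_5 \subset \F_p$ with $|A_j| \ge p^{1/4}$ one has
$$\Big| \sum_{x_1 \in A_1} \cdots \sum_{x_5 \in A_5} \exp\Big(\frac{2\pi i x_1 \cdots x_5}{p}\Big) \Big| \le p^{-\delta} |A_1| \cdots |A_5|.$$
Fix an integer $C > 1/\delta$.

\begin{lemma}
\label{lem:onto}
For $1 \le i \le C$ and $1 \le j \le 5$, let $(s_{ij}(n))_{n \ge 0}$ be a strictly increasing sequence of positive integers of at most exponential growth. For all primes $p$ outside a set of density zero, every element of $\F_p$ has the form
$$\sum_{i = 1}^C \prod_{j = 1}^5 s_{ij}(n_{ij}), \qquad n_{ij} \ge 0.$$
\end{lemma}

\begin{proof}
The differences between the first $\lceil x^{1/4} \rceil$ terms of one sequence have $O(x^{3/4})$ prime factors in total. So for all but $O(x^{3/4})$ primes $p \le x$, each sequence takes at least $p^{1/4}$ values modulo $p$. Let $A_{ij}$ be these sets of values. Dilating one of the sets shows that Bourgain's bound holds for every non-trivial additive character. By orthogonality, the proportion of the tuples in $\prod A_{ij}$ which represent a given element is at least $1/p - p^{-C\delta} > 0$.
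\end{proof}

Let $W$ be non-recursive. For (i), take $s_{ij}(n) = 3^n$ for all $i, j$. By Lemma \ref{lem:onto}, a sum of $C$ powers of $3$ takes every value modulo almost all primes. Substitute such a sum, with $C$ new unknowns, for $z$ in $G_e$. By Section \ref{sec:three}, the resulting congruence is solvable for a set of primes of density one exactly when $e \notin W$.

For (ii), we let one exponent play the part of many by working at inert primes, an idea used in \cite{j2}. Choose $10C$ distinct primes $r_{ij}, q_{ij} > \ell$ with $q_{ij} \equiv 1 \pmod{r_{ij}}$. Let $D^*$ be their product, and let $d^*$ be a primitive root modulo each of them. The residue class in (ii) is $d^*$ modulo $D^*$.

Let $K_{ij}$ be the subfield of $\Q(\zeta_{q_{ij}})$ of degree $r_{ij}$. It is totally real. Let $\eta_{ij} \neq 1$ be the square of a unit of $K_{ij}$, and put $s_{ij}(n) = \operatorname{Tr}(\eta_{ij}^n)$. As a function of a real variable $n$, this is strictly convex and has derivative zero at $n = 0$. Hence it is strictly increasing for $n \ge 0$. Put
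$$z_n = \sum_{i = 1}^C \prod_{j = 1}^5 s_{ij}(n), \qquad v_n = F_e(z_n, n).$$
Then $(v_n)$ is a simple integer linear recurrence which can be computed from $e$.

A prime $p \equiv d^* \pmod{D^*}$ is inert in every $K_{ij}$. As $\eta_{ij}$ has norm one, the period of $s_{ij}$ modulo $p$ divides $(p^{r_{ij}} - 1)/(p - 1)$. These numbers are pairwise coprime. They are also coprime to $p - 1$, because $p \not\equiv 1 \pmod{r_{ij}}$. By Lemma \ref{lem:onto} and the Chinese remainder theorem, for almost all such $p$ the pair $(z_n \bmod p,\ n \bmod (p - 1))$ takes every possible value. If $e \notin W$, it follows from Section \ref{sec:necessity} that almost all primes in our class divide some $v_n$.

Finally let $e \in W$. We have $\gcd(D^*, D_0) = \gcd(D^*, d^* - 1) = 1$. So in the argument leading to \eqref{eq:mertens} we may take $y > D^*$ and sum only over the classes $d \equiv d^* \pmod{D^*}$, at the cost of a constant factor. Hence a set of primes of positive lower density in our class divides no value $F_e(z, n)$, and in particular no $v_n$. \qed

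\end{document}
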